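\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\renewcommand{\SS}{\mathbb S}
\newcommand{\cV}{\mathcal V}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\sca}[2]{\langle #1|#2\rangle}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[Anosov representations extend to quasi-Fuchsian ones]{Anosov representations extend to quasi-Fuchsian representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a torsion-free hyperbolic group. An Anosov representation $\rho:\Gamma\to\OO(q,n)$ with acausal limit set is \emph{quasi-Fuchsian} if this limit set is an $(n-1)$-sphere. Quasi-Fuchsian representations fill entire components of representation spaces; for $q=2$ they are holonomies of globally hyperbolic anti-de Sitter spacetimes. We prove that every Anosov representation with acausal limit set is the restriction to a retract of a quasi-Fuchsian representation into $\OO(q+k,n)$, where $k$ is bounded in terms of $n$. Hence all torsion-free Anosov subgroups of a given semisimple Lie group are retracts of quasi-Fuchsian subgroups of one orthogonal group. We also show that the closed manifolds associated with two quasi-Fuchsian representations of the same group need not be diffeomorphic.
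\end{abstract}

\maketitle

\section{Introduction}

Let $\RR^{q,n}$ denote $\RR^{q+n}$ with a quadratic form having $q\geq1$ negative and $n\geq2$ positive squares, and let $\OO(q,n)$ be its orthogonal group. Let $\Gamma$ be an infinite torsion-free hyperbolic group. A set of isotropic rays is \emph{acausal} if any two of them have negative scalar product. A representation $\rho:\Gamma\to\OO(q,n)$ is \emph{acausal Anosov} if it is projective Anosov \cite{La,GW} and its limit set lifts to an invariant compact acausal set $\Lambda$. These are the lifts of the convex cocompact representations of \cite{DGK}. The set $\Lambda$ always embeds in $\SS^{n-1}$, and we call $\rho$ \emph{quasi-Fuchsian} if $\Lambda$ is a whole $(n-1)$-sphere.

For $q=1$, the quasi-Fuchsian groups are the cocompact lattices of hyperbolic space. For $q=2$ and $\Gamma$ such a lattice, M\'erigot \cite{Me} proved that Anosov representations preserve an acausal sphere and are holonomies of globally hyperbolic anti-de Sitter spacetimes, and Barbot proved the converse \cite{BM}. Their motivation was the classification of these spacetimes, and they asked whether lattices are the only groups which occur \cite[Question 8.7]{BM}. The subject has since developed in several directions:

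-- Quasi-Fuchsian representations form a union of connected components of the space of representations. This is due to Barbot \cite{Ba} for $q=2$ and to Beyrer and Kassel \cite{BK} in general. These components are called \emph{higher higher Teichm\"uller spaces}, provided that they are not reduced to one conjugacy class.

-- Seppi, Smith and Toulisse \cite{SST} proved that a quasi-Fuchsian representation $\sigma$ preserves a unique complete maximal spacelike $n$-submanifold. Its quotient is a closed smooth aspherical manifold, which we denote by $M(\sigma)$.

-- There are quasi-Fuchsian groups which are not lattices: the Coxeter groups of Lee and Marquis \cite{LM}, and the groups of Gromov--Thurston manifolds treated by Monclair, Schlenker and Tholozan \cite{MST}.

These examples are all close relatives of real hyperbolic lattices, and one could still hope that quasi-Fuchsian groups form a narrow class. The present paper shows that they contain, as retracts, all torsion-free Anosov groups. We write $1_k$ for the trivial representation on $\RR^{k,0}$. A subgroup of an orthogonal group is called Zariski dense if its Zariski closure contains the identity component.

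\begin{theo}\label{t.main}
For every $n\geq2$ there is an integer $k(n)$ with the following property. Let $\rho:\Gamma\to\OO(q,n)$ be acausal Anosov and not quasi-Fuchsian. Then there are a closed aspherical $n$-manifold with hyperbolic fundamental group $\Delta$, an integer $k\leq k(n)$, and a quasi-Fuchsian representation $\sigma:\Delta\to\OO(q+k,n)$ such that:
\begin{enumerate}
\item $\Gamma$ is a retract of $\Delta$, and $\sigma|_\Gamma=\rho\oplus1_k$;
\item $\sigma$ is Zariski dense and is not locally rigid.
\end{enumerate}
\end{theo}

\begin{coro}\label{c.main}
Let $G$ be a connected linear semisimple Lie group. There are integers $q,n$ such that every torsion-free Anosov subgroup of $G$ is isomorphic to a retract of a quasi-Fuchsian subgroup of $\OO(q,n)$.
\end{coro}

For instance, starting from a cocompact lattice of $\mathrm{Sp}(2,1)$, we get groups with a higher higher Teichm\"uller space which contain an infinite Kazhdan subgroup. They have no proper action on a Hilbert space or on a locally finite $\mathrm{CAT}(0)$ cube complex. Starting from the groups of \cite{DT}, we get examples with no discrete faithful representation in any simple Lie group of rank one.

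The construction also gives an analogue, for quasi-Fuchsian representations, of the exotic negatively curved manifolds of Farrell and Jones \cite{FJ}.

\begin{theo}\label{t.exotic}
For every large enough $n$ there are a torsion-free hyperbolic group $\Delta$, an integer $q$, and quasi-Fuchsian representations $\sigma_1,\sigma_2:\Delta\to\OO(q,n)$ such that $M(\sigma_1)$ and $M(\sigma_2)$ are homeomorphic but not diffeomorphic.
\end{theo}

Our method needs additional negative directions. It does not decide whether similar statements hold within $\OO(2,n)$, or whether $\Delta$ can be a lattice in Theorem~\ref{t.exotic}.

The proof has three steps. In \S\ref{s.fill} we realize $\Gamma$ as the fundamental group of a spacelike $n$-manifold with a conical end. In \S\ref{s.right} we use a bounded number of new negative directions to crumple this end into a union of right-angled orthants. In \S\ref{s.close} we replace each orthant by a compact hyperbolic manifold with corners. The topological scheme of the last step comes from the reflection trick of Davis \cite{Da} and from the strict hyperbolization of Charney and Davis \cite{CD}, in the relative form studied by Belegradek \cite{Be}. What has to be done here is to carry a given linear representation through this scheme without increasing the number of positive squares. The use of folds to build piecewise linear isometric maps goes back to Zalgaller \cite{Za}.

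\section{Preliminaries}

\subsection{Spacelike maps}
Let $V=\RR^{q,n}$, with quadratic form $Q$ and scalar product $\sca{\cdot}{\cdot}$. Fix an orthogonal splitting $V=V_+\oplus V_-$ into a positive and a negative subspace, and the Euclidean norm for which $Q(x)=\|x_+\|^2-\|x_-\|^2$. Put $Jx=x_+-x_-$. We denote by $\SS(V)$ the sphere of rays and by $H(V)$ the quadric $\{Q=-1\}$.

\begin{defi}
A continuous map $f$ from a topological $n$-manifold to $V$ is \emph{spacelike} if every point has a neighborhood on which $f$ is injective and satisfies, for some $c>0$,
\[Q(f(x)-f(y))\geq c\,\|f(x)-f(y)\|^2.\]
\end{defi}

By invariance of domain, this means that $f_+$ is a local homeomorphism and that $f_-$ is locally a Lipschitz function of $f_+$ with constant less than $1$. The condition does not depend on the splitting. It is stable under perturbations with small Lipschitz constant.

\begin{remark}\label{r.psi}
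Add to $V$ an orthogonal vector $o$ with $Q(o)=-1$, and define near $0$
\[\Psi(z)=z+\sqrt{1+Q(z)}\,o\ \in H(V\oplus\RR o).\]
The differential of $\sqrt{1+Q}$ vanishes at $0$. So if $f$ is spacelike, then $\Psi\circ f$ is spacelike near any zero of $f$, and $\Psi\circ(\kappa f)$ is spacelike near a given compact set for small $\kappa>0$.
\end{remark}

\begin{lemma}\label{l.entire}
Let $M$ be a closed connected topological $n$-manifold, and let $f:\wt M\to H(V)$ be spacelike and equivariant for a representation $\pi_1M\to\OO(q,n)$. Then $f_+:\wt M\to V_+$ is a homeomorphism, and $\sca{f(x)}{f(y)}<-1$ for $x\neq y$.
\end{lemma}

\begin{proof}
Choose a continuous equivariant family of Euclidean norms on $V$ indexed by $\wt M$. Measuring the images of paths with these norms defines an invariant length metric on $\wt M$. It is complete because $M$ is compact. Compactness also makes the constant $c$ uniform for these norms. Since $Q(z)\leq\|z_+\|^2$, the local homeomorphism $f_+$ multiplies lengths by at least $\sqrt c$. Thus segments can be lifted, so $f_+$ is a covering map, hence a homeomorphism. Following the segment from $f_+(x)$ to $f_+(y)$ gives $Q(f(x)-f(y))>0$.
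\end{proof}

\subsection{Acausal Anosov representations}
A linear representation is projective Anosov if and only if the ratio of its first two singular values grows exponentially with word length \cite{BPS}. Thus an acausal Anosov representation remains so when we add a trivial representation, or an orthogonal representation with finite image, or when we take an odd tensor power.

\begin{remark}\label{r.end}
Let $\Gamma\to\mathrm{GL}(d,\RR)$ be projective Anosov, with boundary maps $\xi,\xi^*$. Then the representation on $\operatorname{End}(\RR^d)^{\otimes2}$ is acausal Anosov for the opposite of the tensor square of the trace form. Indeed it has the required gap, and its limit rays are spanned by the vectors $\zeta\otimes\zeta$ with $\zeta=\xi\otimes\xi^*$. The scalar product of two of them is $-\operatorname{tr}(\zeta\zeta')^2$, which is negative by transversality.
\end{remark}

Let $\rho$ be acausal Anosov. We write $\gamma x$ for $\rho(\gamma)x$, and we use the usual description of the dynamics \cite{GW,BPS}: every sequence of distinct elements of $\Gamma$ has a subsequence $\gamma_j$ such that
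\begin{equation}\label{e.dyn}
\rho(\gamma_j)/\|\rho(\gamma_j)\|\longrightarrow\big(x\mapsto-\sca{x}{\lambda^-}\lambda^+\big).
\end{equation}
Here $\lambda^\pm$ are the unit vectors on the rays of $\Lambda$ which correspond to the limits of $\gamma_j^{\pm1}$ in $\partial\Gamma$.

Let $\wh\Lambda\subset V$ be the union of $0$ and the rays of $\Lambda$, let $C$ be its convex hull, and put
\[\Omega=\{x\in V:\ \sca{x}{\lambda}<0\text{ for all }\lambda\in\Lambda\}.\]
Acausality gives $C\setminus\wh\Lambda\subset\Omega\cap\{Q<0\}$. In particular the open convex cone $\Omega$ is not empty, and $C$ is closed and contains no line. By duality, $C=\{x:\sca xy\leq0\text{ for all }y\in\Omega\}$.

\begin{lemma}\label{l.dyn}
\begin{enumerate}
\item If $D\subset\Omega$ is compact, then for all but finitely many $\gamma$ we have $\sca{\gamma x}{y}<0$ on $D\times D$.
\item If $\Sigma\subset\SS(V)$ is closed and invariant and $\Sigma\setminus\Lambda\subset\SS(\Omega)$, then $\Gamma$ acts freely, properly and cocompactly on $\Sigma\setminus\Lambda$.
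\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) and properness follow from \eqref{e.dyn}. The action is then free because $\Gamma$ is torsion-free.

Every $\lambda\in\Lambda$ is a conical limit point. So there is a sequence as in \eqref{e.dyn} with $\lambda^+=\lambda$ and $\gamma_j^{-1}\lambda\to\mu\neq\lambda^-$. The differentials of the $\gamma_j$ on $\SS(V)$ tend to zero near $\mu$, so some $\gamma_j^{-1}$ expands a neighborhood of $\lambda$ by a factor at least $2$. By compactness of $\Lambda$ there is $\eta>0$ such that, whenever $0<d(x,\Lambda)<\eta$, some $\gamma$ satisfies $d(\gamma x,\Lambda)\geq2d(x,\Lambda)$. Hence every orbit in $\Sigma\setminus\Lambda$ meets the compact set $\Sigma\cap\{d(\cdot,\Lambda)\geq\eta\}$.
\end{proof}

\subsection{A criterion for being quasi-Fuchsian}
The following statement combines \cite[Corollary 1.11]{BK} with \cite{DGK} and \cite[Corollary 11.10]{DGK2}.

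\begin{theo}\label{t.BK}
Let $q,n\geq2$. Let $\Delta\subset\OO(q,n)$ be a torsion-free hyperbolic group which acts properly and cocompactly on a subset $S$ of $H(V)$. Assume that $S$ is the graph of a map $V_+\to V_-$ and that $\sca xy<-1$ for distinct $x,y\in S$. Then $\Delta$ is quasi-Fuchsian.
\end{theo}

\section{Conical fillings}\label{s.fill}

In this section $\rho:\Gamma\to\OO(V)$ is acausal Anosov. Conjugates and subgradients of convex functions are taken with respect to the indefinite product. Thus $f^*(y)=\sup_x(\sca xy-f(x))$, and $y\in\partial f(x)$ means $f(x)+f^*(y)=\sca xy$. These operations commute with $\OO(V)$. For a real number $t$ we write $t^+=\max(t,0)$.

\subsection{An invariant barrier}

\begin{lemma}\label{l.phi}
There is an invariant lower semicontinuous convex function $\varphi:V\to[0,+\infty]$, positively homogeneous of degree $2$, such that:
\begin{enumerate}
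\item $\varphi$ is finite exactly on $\Omega\cup\wh\Lambda$ and vanishes exactly on $C$;
\item $\varphi$ is locally $C^{1,1}$ on $\Omega$ and locally strongly convex on $\Omega\setminus C$;
\item $\varphi^*$ is finite on $\Omega$, is infinite outside $\overline\Omega$, and vanishes exactly on $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z\in\Omega$ put $\varphi_z(y)=\sum_{\gamma}(\sca{\gamma z}{y}^+)^2$. This function vanishes on $C$, and by Lemma~\ref{l.dyn} the sum is locally finite on $\Omega$. Let $(D_j)$ be an exhaustion of $\Omega$ by compact convex sets.

Choose $z_j\in\Omega$ whose directions are dense in $\SS(\Omega)$, so short that $\varphi_{z_j}$ has $C^{1,1}$ norm at most $2^{-j}$ on $D_j$. Put $\varphi'=\sum_j\varphi_{z_j}$. If $y\notin C$, the open cone $\{z\in\Omega:\sca zy>0\}$ is not empty, so the $z_j$ which it contains span $V$. Hence $\varphi'(y)>0$, and $\varphi'$ is strongly convex near $y$ if $y\in\Omega$.

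Now let $y\notin\Omega\cup\wh\Lambda$. There are a nonzero $\lambda\in\wh\Lambda$ with $\sca\lambda y\geq0$ and, since $y\notin C$, a vector $z'\in\Omega$ with $\sca{z'}{y}>0$. For $t>0$ the vector $z=z'+t\lambda$ lies in $\Omega$ and $\sca zy>0$. On $D_j$, the function $\sca{\gamma\lambda}{\cdot}$ is negative for all $\gamma$, and $\sca{\gamma z'}{\cdot}$ is negative for all but finitely many. So $\varphi_z$ vanishes on $D_j$ for large $t$. By compactness there is therefore a finite sum $\psi_j$ of functions $\varphi_z$ which vanishes on $D_j$ and is at least $1$ on
\[\{y\notin\Omega:\ \|y\|=1,\ d(y,\wh\Lambda)\geq1/j\}.\]
The function $\varphi=\varphi'+\sum_j\psi_j$ satisfies (1) and (2).

Since $\varphi\geq(\sca{z_j}{\cdot}^+)^2$, the conjugate $\varphi^*$ is finite on the convex cone spanned by the $z_j$, which is $\Omega$. The rest of (3) follows from (1) and homogeneity.
\end{proof}

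\subsection{Invariant spacelike cones}
An \emph{entire cone} is the graph of a positively homogeneous $1$-Lipschitz map $V_+\to V_-$. The next lemma uses the averaging of Asplund \cite{As} (see also \cite{AR}), and the relation between self-conjugate functions and maximal monotone operators (cf.\ \cite{BS}).

\begin{lemma}\label{l.weak}
There is an invariant entire cone $X_0$.
\end{lemma}

\begin{proof}
Put $f_0=\varphi$ and $f_{j+1}=(f_j+f_j^*)/2$. Conjugation is convex and order reversing, so $f_j^*\leq f_{j+1}^*\leq f_{j+1}\leq f_j$ for $j\geq1$. Let $h=\sup_{j\geq1}f_j^*$. On $\Omega$ these functions are finite and $f_j^*=2f_{j+1}-f_j$, so $h=\lim f_j$ there. From $f_j^*\leq h\leq f_j$ we get $f_j^*\leq h^*\leq f_j$. Thus $h=h^*$ on $\Omega$. Both functions are infinite outside $\overline\Omega$, as is $f_1^*$, because $f_1$ vanishes on $C$. Being convex and lower semicontinuous, they agree everywhere.

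Hence $\sca xy\leq h(x)+h(y)$, and in particular $h\geq Q/2$. The set $X_0=\{h=Q/2\}$ is an invariant cone on which $Q(x-y)\geq0$. It remains to find a point of $X_0$ above a given $a\in V_+$. Let $x$ minimize $h(x)-\sca ax+\|x-a\|^2/2$. Then $y=a-J(x-a)$ lies in $\partial h(x)$, so $h(x)+h(y)=\sca xy$ and
\[4\|x_+-a\|^2=Q(x-y)=\big(Q(x)-2h(x)\big)+\big(Q(y)-2h(y)\big).\]
Both terms on the right are nonpositive. So $x_+=a$ and $x\in X_0$.
\end{proof}

The cone $X_0$ may contain lightlike segments and may lie in $\partial\Omega$. The barrier removes both defects.

\begin{prop}\label{p.cone}
There is an invariant entire cone $X$ such that $X\setminus\wh\Lambda$ is spacelike and contained in $\Omega$.
\end{prop}

\begin{proof}
Define
\[X=\{m+p:\ p\in\partial\varphi(m),\ m-p\in X_0\}.\]
This is an invariant cone. Write $x=m+p$ and $y=m-p$. For $p\in\partial\varphi(m)$, homogeneity gives $\sca mp=2\varphi(m)=2\varphi^*(p)$, so
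\begin{equation}\label{e.cay}
Q(x)=Q(y)+8\varphi(m),\qquad\text{and}\qquad \varphi(m)=0\ \Rightarrow\ m,p\in C.
\end{equation}
For two points of $X$ we have
\begin{equation}\label{e.mon}
Q(x-x')=Q(y-y')+4\sca{m-m'}{p-p'}\geq4\sca{m-m'}{p-p'}\geq0.
\end{equation}

We show that $X$ has a point above every $a\in V_+$. Let $X_0$ be the graph of $u$. For $b\in V_-$, minimizing $\varphi(m)+\|m-a-b\|^2/2$ gives a unique pair with $p\in\partial\varphi(m)$ and $m+Jp=a+b$, that is, $x_+=a$ and $y_-=b$. This pair is a continuous homogeneous function of $(a,b)$. We need a fixed point of the map $b\mapsto u(y_+)$. If there is none, Brouwer's theorem gives arbitrarily large $b$ with $\|u(y_+)\|\geq\|b\|$. Rescaling and passing to a limit, we get a pair with $x_+=0$ and $\|y_+\|\geq\|y_-\|=1$. Then $Q(x)\leq0\leq Q(y)$, and \eqref{e.cay} forces $x=0$ and $m,p\in C$. As $C$ contains no line, $m=p=0$, a contradiction. So $X$ is an entire cone.

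Let $x\in X$. If $\varphi(m)=0$, then $x\in C$ and $Q(x)\geq0$, so $x\in\wh\Lambda$. Otherwise $m\in\Omega\setminus C$ and $p\in\overline\Omega$, so $x\in\Omega$. In this case strong convexity near $m$ and \eqref{e.mon} show that $m'\to m$ when $x'\to x$. For $x',x''\in X$ near $x$ we then have $Q(x'-x'')\geq c\|m'-m''\|^2$. Since $\partial\varphi$ is Lipschitz near $m$, this is at least $c'\|x'-x''\|^2$.
\end{proof}

\subsection{Acausal Anosov representations have conical fillings}

\begin{defi}
A \emph{conical filling} of $\rho$ is a compact aspherical smooth $n$-manifold $K$ with $\pi_1K=\Gamma$, together with an equivariant smooth spacelike immersion
\[F:\wt K\cup\big(\wt L\times[1,+\infty)\big)\to V\]
such that $F(\ell,r)=r\,v(\ell)$ with $Q(v)=1$. Here $L=\partial K$ and $\wt L=\partial\wt K$.
\end{defi}

\begin{prop}\label{p.fill}
The representation $\rho$ has a conical filling in which $\wt L$ is homeomorphic to an open subset of $\SS(V_+)$ whose complement lies in the projection of $\Lambda$. In particular $L\neq\emptyset$ unless $\rho$ is quasi-Fuchsian.
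\end{prop}

\begin{proof}
Apply Proposition~\ref{p.cone} in $V\oplus\RR$, where the new coordinate $e$ is positive and invariant. Let $Z=X\setminus\wh\Lambda$, an $(n+1)$-manifold, and let $f$ be its inclusion. By Lemma~\ref{l.dyn}, $\Gamma$ acts freely, properly and cocompactly on $\SS(Z)$.

We first smooth $f$. Cover $\SS(Z)/\Gamma$ by the images of finitely many open cones $U_i\subset Z$, where $\SS(U_i)$ is relatively compact in an open set $\SS(U'_i)$ disjoint from its translates. We treat them in turn. The current map $f_+$ gives local coordinates on $U_i'$. In these coordinates let $\bar f_-$ be the average of $f_-$ over rotations, for a smooth density concentrated near the identity. Replace $f_-$ by $f_-+\chi(\bar f_--f_-)$, where $\chi$ is a smooth cutoff function, homogeneous of degree $0$, supported in $U_i'$ and equal to $1$ on $U_i$. Extend this change equivariantly. If the density is concentrated enough, the local Lipschitz constant remains less than $1$. The image is now locally a smooth submanifold along $U_i$, and wherever it was before. In the end $Z$ has a smooth structure for which $f=(x,e)$ is a homogeneous equivariant spacelike immersion. The function $e$ has not been changed.

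Since $e$ is a coordinate of $f_+$, it is a submersion. The slice $\{e=1\}$ is homeomorphic to $V_+$, and $x$ restricts to a spacelike immersion of it in $V$. This slice is the interior of the cocompact manifold $\SS(\{e\geq0\})$, whose boundary $\wt L=\SS(X\cap V)\setminus\Lambda$ is as in the statement.

For small $e_0$, the set $\{Q(x)=1,\ 0\leq e\leq e_0\}$ is an equivariant collar $\wt L\times[0,e_0]$. Write $x=v(\ell,e)$ on it. The end of the slice is then parametrized by $r\,v(\ell,1/r)$, $r\geq1/e_0$. Replace this map by $r\,v(\ell,\chi(r/R)/r)$, where now $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,+\infty)$. After rescaling by $1/R$, the part $R\leq r\leq2R$ converges in $C^1$ to the spacelike immersion $r\,v(\ell,0)$ as $R\to\infty$. So the new map is spacelike for large $R$. It remains to cut at $r=2R$ and rescale.
\end{proof}

\section{Right-angled ends}\label{s.right}

\subsection{Folding}
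Let $T_0$ be a triangulation of a closed manifold $L$. The cone $cL$ is the set of combinations $\sum s_i[i]$, with $s_i\geq0$, of vertices lying in a common simplex. We call the $s_i$ the \emph{coordinates} of $T_0$, and put $r=\sum s_i$. A function on $cL$ is \emph{$T$-linear}, for a subdivision $T$, if it is linear on the cone over each simplex of $T$. It is \emph{PL} if it is $T$-linear for some $T$.

\begin{lemma}\label{l.fold}
For every $m$ there is $c>0$ with the following property. Let $f$ be obtained from functions $f_1,\dots,f_m$ by at most $m$ operations, each an absolute value or a linear combination of two functions with coefficients in $[-m,m]$. Then $\sum f_i^2-cf^2$ is a sum of squares of linear combinations of the $f_i$ and of the intermediate results.
\end{lemma}

\begin{proof}
Use induction and the identities $|f|^2=f^2$ and
\[(a^2+b^2)(f^2+g^2)=(af+bg)^2+(bf-ag)^2.\qedhere\]
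\end{proof}

Maxima and minima are built from these operations. By averaging, the lemma applies to several functions $f$ at once. Recall also that a sum of squares of elements of a $d$-dimensional space can be rewritten with $d$ squares.

\begin{lemma}\label{l.sub}
Let $\mathcal F$ be a finite family of PL functions. There are $\varepsilon>0$ and a subdivision $T$ of $T_0$, with coordinates $t_i$, such that:
\begin{enumerate}
\item $T$ is the barycentric subdivision of some triangulation, and the elements of $\mathcal F$ are $T$-linear;
\item $\sum s_i^2-\varepsilon\sum t_i^2$ is a sum of squares of $T$-linear functions, each supported in the union of the simplices of $T_0$ which meet one given simplex.
\end{enumerate}
Suppose that each vertex of $T_0$ lies in at most $m$ simplices, and that each simplex is cut by at most $m$ hyperplanes into pieces on which $\mathcal F$ is linear. Then the number of simplices of $T$ in a simplex of $T_0$ is bounded in terms of $m$.
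\end{lemma}

\begin{proof}
Given a simplex of $T_0$ and one of its hyperplanes, take the edges of the current triangulation which lie in this simplex and cross the hyperplane. Perform a stellar subdivision of each of them at the crossing point. No new crossing edge appears in this simplex, so the hyperplane section becomes a subcomplex. Doing this for all simplices and hyperplanes makes $\mathcal F$ linear. Let $T$ be the barycentric subdivision of the result.

To get the bound, color the simplices of $T_0$ with boundedly many colors, so that no simplex meets two of the same color, and treat one color at a time. Each simplex is then affected boundedly many times. Each time, the number of edges subdivided is bounded by induction.

For (2), subdivide an edge at $a[i]+b[j]$, still writing $s_i$ for the current coordinates. The new coordinate is $s=\min(s_i/a,s_j/b)$, and $s_i,s_j$ are replaced by $s_i-as$ and $s_j-bs$. In the barycentric subdivision, the coordinate of the barycenter of a simplex $S$ is
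\[|S|\,\big(\min_{i\in S}s_i-\max_{j\in\operatorname{lk}S}s_j\big)^+,\]
an empty maximum being $0$. In both cases all intermediate results are linear on the new triangulation and have supports as required. Apply Lemma~\ref{l.fold} at each step.
\end{proof}

\subsection{Conical ends can be made right-angled}
Let $(K,F)$ be a conical filling with $L\neq\emptyset$. A triangulation of $L$ identifies $\wt L\times[1,+\infty)$ with the part $\{r\geq1\}$ of the cone $c\wt L$.

\begin{prop}\label{p.sos}
There is an integer $k_0(n)$ with the following property. There are a smooth triangulation $T$ of $L$ which is a barycentric subdivision, an equivariant $T$-linear map $\wh v:c\wt L\to V$ whose image spans $V$, a $T$-linear map $y:cL\to\RR^{k_0(n)}$ and $\varepsilon>0$, such that
\begin{equation}\label{e.sos}
Q(\wh v)=\varepsilon\sum t_i^2+\|y\|^2\qquad\text{on }cL.
\end{equation}
Moreover $F$ can be modified on $\{r\geq1\}$, remaining equivariant and spacelike, so that $F=\wh v$ on $\{r\geq2\}$.
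\end{prop}

\begin{proof}
\emph{Step 1: approximation.} By Nash's theorem \cite{Na}, the Riemannian manifold $(L,v^*Q)$ embeds isometrically in an arbitrarily small ball of $\RR^N$, with $N=N(n)$. So it has an isometric embedding $g$ in the flat torus $\{|z_1|=\dots=|z_N|=N^{-1/2}\}$ of the unit sphere of $\CC^N$.

We use Whitney's triangulation \cite[Chapter IV.B]{Wh}, \cite{BKW}. For arbitrarily small $\delta$ there is a smooth triangulation $T_0$ of $L$ whose secant simplices in $\CC^N$ have diameter at most $\delta$ and altitudes at least $c(n)\delta$, the triangulating map being the nearest point projection. In what follows, \emph{uniform} means depending only on $n$ once $\delta$ is small. The constants in $O(\cdot)$ may depend on $v$ and $g$, but not on $\delta$. The number of simplices at a vertex of $T_0$ is uniformly bounded.

Let $\wh g$ and $\wh v$ be the $T_0$-linear maps with the same vertex values $g_i,v_i$ as $g$ and $v$. Move the $v_i$ equivariantly by $O(\delta^3)$ inside $\{Q=1\}$ so that they span $V$. The difference $\wh v-rv$ has Lipschitz constant $O(\delta)$ on a fundamental domain. So interpolation between $rv$ and $\wh v$ on $\{1\leq r\leq2\}$ proves the last assertion.

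If $i,i'$ are adjacent and at distance $d$ in $L$, both $Q(v_i-v_{i'})$ and $\|g_i-g_{i'}\|^2$ equal $d^2+O(\delta^3)$. Since $Q(v_i)=\|g_i\|^2=1$, we get
\begin{equation}\label{e.err}
Q(\wh v)=\|\wh g\|^2+\sum_{\text{edges}}e_{ii'}s_is_{i'},\qquad e_{ii'}=O(\delta^3).
\end{equation}
Call a function \emph{local} if its support is the cone over a set of diameter at most a uniform multiple of $\delta$. Call a sum of squares of PL functions \emph{admissible} if all its terms, except a uniformly bounded number, are local. We claim that, for a uniform $c>0$,
\begin{equation}\label{e.claim}
\|\wh g\|^2=c\,\delta^2\sum s_i^2+\text{an admissible sum}.
\end{equation}

\emph{Step 2: extracting local squares.} Let $A$ be a large uniform constant, and choose $\alpha\in[A\delta,2A\delta]$ such that $2\pi/\alpha$ is a multiple of $3$. Let $\omega\in\CC$ be the unit number of argument $\alpha$. Write each component of $\wh g$ as $\wh g_a=\sum_j\theta_{a,j}\omega^j$, where the $\theta_{a,j}$ are nonnegative and at each point only two consecutive ones can be nonzero. For $\kappa\in\ZZ/3$ put $\Theta_{a,\kappa}=\sum_{j\equiv\kappa}\theta_{a,j}$. Then
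\begin{equation}\label{e.theta}
\|\wh g\|^2=\cos\alpha\sum_a\Big(\sum_j\theta_{a,j}\Big)^2+(1-\cos\alpha)\sum_{a,\kappa}\Theta_{a,\kappa}^2.
\end{equation}
For $\mathbf j=(j_1,\dots,j_N)$ consider the box $U_{\mathbf j}=\bigcap_a\{\theta_{a,j_a}>0\}$, and put
\[b_{\mathbf j}=12\sqrt N\min_a\theta_{a,j_a},\qquad
\psi_{\mathbf j,a,\kappa}=\min(\Theta_{a,\kappa},b_{\mathbf j}),\qquad
\beta_{\mathbf j}=\big(b_{\mathbf j}-\max_{a,\kappa}\Theta_{a,\kappa}\big)^+.\]
These functions vanish outside $U_{\mathbf j}$. They are local because $g$ is an embedding.

The boxes in one class modulo $3$ are disjoint. The sum of the $b_{\mathbf j}$ over such a class is $12\sqrt N\min_a\Theta_{a,j_a}$. So the corresponding sums of the $\psi_{\mathbf j,a,\kappa}$ and of the $\beta_{\mathbf j}$ are obtained from the $\Theta$'s by a uniform number of operations. By disjointness, the square of each of these sums is the sum of the squares. There are $3^N$ classes, so Lemma~\ref{l.fold} gives a uniform $c_1>0$ such that
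\begin{equation}\label{e.box}
\sum\Theta_{a,\kappa}^2-c_1\sum_{\mathbf j}\Big(\beta_{\mathbf j}^2+\sum_{a,\kappa}\psi_{\mathbf j,a,\kappa}^2\Big)
\end{equation}
is a sum of a uniform number of squares.

\emph{Step 3: recovering the coordinates.} Fix a vertex $i$ of $T_0$, and choose $\mathbf j$ with $\theta_{a,j_a}([i])\geq1/(2\sqrt N)$ for all $a$. If $A$ is large, then $\theta_{a,j_a}\geq r/(4\sqrt N)$ on the star of $i$. As $\Theta_{a,\kappa}\leq2r$, we have $\beta_{\mathbf j}\geq r$ on this star, and hence $\beta_{\mathbf j}\geq s_i$ everywhere. Where $\beta_{\mathbf j}>0$ we have $\psi_{\mathbf j,a,\kappa}=\Theta_{a,\kappa}$.

Put $r'=\operatorname{Re}(\omega^{-j_1}\wh g_1)$ and $\xi_a=\operatorname{Im}(\omega^{-j_a}\wh g_a)/\sin\alpha$. These functions are $T_0$-linear. On $U_{\mathbf j}$ they are given by
\[r'=\Theta_{1,j_1}+\cos\alpha\,(\Theta_{1,j_1-1}+\Theta_{1,j_1+1}),\qquad\xi_a=\Theta_{a,j_a+1}-\Theta_{a,j_a-1}.\]
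Identify the tangent spaces of the torus with $\RR^N$, and let $\pi$ be the orthogonal projection on the tangent space of $g(L)$ at $g_i$. On a ball around $i$ whose radius is a uniform multiple of $\delta$, the map $\pi\xi/r'$ is a similarity of ratio comparable to $1/\delta$, up to a distortion which tends to $1$. Therefore $(r',\pi\xi)$ maps a conical neighborhood of $U_{\mathbf j}$ homeomorphically on the cone over a ball of uniform radius in $\{1\}\times\RR^{n-1}$. It is linear on simplices, and the image simplices have uniform size and thickness.

In this chart $s_i$ has a uniform number of linear pieces, with uniformly bounded coefficients. A continuous piecewise linear function on a convex set is a maximum of minima of its linear pieces \cite{Ov}. So $s_i=E_i(\Theta)$ on $U_{\mathbf j}$, for an expression $E_i$ as in Lemma~\ref{l.fold} with uniform $m$. It follows that
\[s_i=\min\big(\beta_{\mathbf j},E_i(\psi_{\mathbf j})^+\big)\qquad\text{on all of }cL,\]
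as one checks separately where $\beta_{\mathbf j}>0$ and where $\beta_{\mathbf j}=0$. All intermediate results in this formula vanish outside $U_{\mathbf j}$, and each $\mathbf j$ serves for a uniform number of vertices. Lemma~\ref{l.fold}, together with \eqref{e.theta} and \eqref{e.box}, proves \eqref{e.claim}.

\emph{Step 4: conclusion.} In \eqref{e.err} write
\[e_{ii'}s_is_{i'}=\tfrac12|e_{ii'}|(s_i\pm s_{i'})^2-\tfrac12|e_{ii'}|(s_i^2+s_{i'}^2).\]
For small $\delta$ the negative terms are absorbed by \eqref{e.claim}. So $Q(\wh v)-\frac c2\delta^2\sum s_i^2$ is an admissible sum. Each simplex of $T_0$ meets a uniform number of sectors and boxes. It is therefore cut by a uniform number of hyperplanes into pieces on which all the functions used are linear. Lemma~\ref{l.sub} gives a subdivision $T$, with a uniform number of simplices in each simplex of $T_0$, such that $Q(\wh v)-\varepsilon\sum t_i^2$ is an admissible sum of squares of $T$-linear functions.

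Assign each local term to a vertex of $T_0$ near its support. The functions assigned to one vertex lie in a space of uniform dimension, so we may assume that their number is uniform. Color the vertices with a uniform number of colors, so that functions assigned to different vertices of the same color have disjoint supports. Such functions can be added without changing the sum of their squares. This leaves a uniform number of squares, which define $y$.
\end{proof}

Let $U$ be the target of $y$, with the negative definite form $-\|\cdot\|^2$ and the trivial action of $\Gamma$. Put
\[W=V\oplus U,\qquad w=\varepsilon^{-1/2}(\wh v,y):c\wt L\to W.\]
Let $\wt T$ be the lift of $T$ to $\wt L$. We write $w_i$ for the value of $w$ at a vertex $i$ of $\wt T$.

\begin{coro}\label{c.right}
The vectors $w_i$ associated with the vertices of a simplex of $\wt T$ are orthonormal. There is an equivariant spacelike map $F':\wt K\cup\{r\geq1\}\to W$ which equals $w$ for large $r$. In particular $w$ is spacelike outside the apex.
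\end{coro}

\begin{proof}
By \eqref{e.sos}, $Q(w)=\sum t_i^2$, which is the first assertion. Put $F'=\varepsilon^{-1/2}(F,\chi(r)y)$, where $\chi$ increases from $0$ on $\wt K\cup\{r\leq2\}$ to $1$ for large $r$, and $r\chi'(r)\leq\eta$. On each simplicial cone, for $r\geq2$, the induced metric is
\[\varepsilon^{-1}\big(Q(d\wh v)-\|\chi\,dy+\chi'y\,dr\|^2\big)\geq(1-O(\eta))\sum dt_i^2.\]
It is positive for small $\eta$. The positive component $\varepsilon^{-1/2}F_+$ is a local homeomorphism. As a function of it, the negative component is piecewise smooth on $\{r\geq2\}$, with differential of norm less than $1$ on each closed piece. So $F'$ is spacelike.
\end{proof}

\section{Acausal Anosov representations extend to quasi-Fuchsian ones}\label{s.close}

\subsection{A hyperbolic manifold with corners}
The following construction is standard, cf.\ \cite{CD}. We include it because we need Zariski density.

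\begin{lemma}\label{l.P}
There is a compact connected hyperbolic $n$-manifold $P$ with right-angled corners whose facets are colored by $1,\dots,n$, the facets through any point having distinct colors. It has at least one vertex, and its holonomy is Zariski dense in $\OO(1,n)$.
\end{lemma}

\begin{proof}
Consider the form $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. For an integer $m\geq3$, let $A_m$ be the group of isometries of $\HH^n$ with coefficients in $\ZZ[\sqrt2]$ which are congruent to the identity modulo $m$. It is a torsion-free cocompact lattice. Give the color $i$ to the hyperplanes $\gamma e_i^\perp$, $\gamma\in A_m$.

The number $b=\sca{\gamma e_i}{\gamma'e_j}$ is congruent to $\delta_{ij}$ modulo $m$. Its Galois conjugate is a scalar product of Euclidean unit vectors, so lies in $[-1,1]$. Taking the norm of $b-\delta_{ij}$ shows that $b=\delta_{ij}$ or $|b-\delta_{ij}|\geq m^2/2$. If $b=1$, the two vectors are equal. So two distinct hyperplanes of the family are either orthogonal with different colors, or at a distance which tends to infinity with $m$. Let $\wt P$ be the chamber of this arrangement which is the positive orthant near the origin. Let $P$ be its quotient by its stabilizer. It is compact.

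For density it suffices to show that, for large $m$, the ideal boundary of $\wt P$ lies in no proper round subsphere. Fix finitely many small balls of $\SS^{n-1}$, inside the open positive orthant, such that no proper subsphere meets them all. Let $B_0$ be one of them, of radius $r_0$. Each hyperplane of the family which misses the origin cuts off a cap in $\SS^{n-1}$, and all these caps are small when $m$ is large.

Choose $c>0$ such that, in a ball of radius $r$, any $n$ caps of radius at most $cr$ leave room for a closed ball of radius $cr$. The hyperplanes whose caps have radius in $[c^2r,cr]$ and meet a given ball of radius $r$ pass within bounded distance of one point. For large $m$ there are thus at most $n$ of them. By induction we get nested closed balls $B_j$ of radius $c^jr_0$, where $B_j$ avoids all caps of radius greater than $c^{j+1}r_0$. Their common point is an ideal point of $\wt P$ in $B_0$.
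\end{proof}

Let $P_i$ be the union of the facets of color $i$, and $\nu_i$ its inward unit normal. For $x\in P$ put $I(x)=\{i:x\notin P_i\}$. Thus the vertices of $P$ are the points with $I(x)=\emptyset$. Let $E$ be the flat $\RR^{1,n}$-bundle of the hyperbolic structure. We regard $x$ and $\nu_i$ as vectors of the fiber $E_x$.

\subsection{The closed manifold}\label{ss.M}
We keep the data of Corollary~\ref{c.right}. Since $T$ is a barycentric subdivision, its vertices are colored by $1,\dots,n$, and every top simplex $S$ of $\wt T$ has one vertex $S(i)$ of each color. Let $\wh Y$ be the union of copies $P\times\{S\}$ of $P$, one for each top simplex of $\wt T$, glued by the rule
\[(x,S)\sim(x,S')\quad\text{if }S(i)=S'(i)\text{ for all }i\in I(x).\]
If $I(x)\neq\emptyset$, a neighborhood of the class of $(x,S)$ is homeomorphic to a neighborhood in $c\wt L$ of an interior point of the cone over the face $\{S(i):i\in I(x)\}$. So $\wh Y$ is an $n$-manifold there. Each vertex of $P$ gives one \emph{cone point} of $\wh Y$, fixed by $\Gamma$. Writing the nearby points of $P$ as $\sqrt{1+\|t\|^2}\,x+\sum t_i\nu_i$ identifies a neighborhood of this cone point with a neighborhood of the apex of $c\wt L$.

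Choose $R$ such that $F'=w$ near $\{\|t\|\geq R\}$, and let $\wt K_R$ be the complement of $\{\|t\|>R\}$ in the domain of $F'$. For a small $\kappa>0$, remove the neighborhood $\{\|t\|<\kappa R\}$ of each cone point and glue in a copy of $\wt K_R$, by the map $t\mapsto\kappa t$. We get a connected $n$-manifold $\wh M$ on which $\Gamma$ acts freely, properly and cocompactly. Put
\[M=\wh M/\Gamma,\qquad\Delta=\pi_1M.\]
The covering $\wh M\to M$ defines a homomorphism $\varrho:\Delta\to\Gamma$. It restricts to the identity on the fundamental group of a copy of $\wt K_R/\Gamma$. We fix such a copy, and so regard $\Gamma$ as a retract of $\Delta$.

\subsection{The spacelike structure}\label{ss.V}
Let $N_S\subset W$ be the orthogonal of $w_{S(1)},\dots,w_{S(n)}$. Over $P\times\{S\}$ consider the flat bundle $E\oplus N_S$. Let $E'_x\subset E_x$ be the orthogonal of the $\nu_i$, $i\notin I(x)$. Sending these $\nu_i$ to the $w_{S(i)}$ gives an isometry
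\begin{equation}\label{e.fiber}
E_x\oplus N_S\simeq E'_x\oplus\{w_{S(i)}:i\in I(x)\}^\perp.
\end{equation}
The right-hand side depends only on the class of $(x,S)$, and we use it to glue the fibers.

The result is a flat orthogonal bundle $\cV$ over $\wh Y$, with fiber $W\oplus\RR o$. To see this, choose an isometry from $E'_x$ to the span of $o$ and the $w_{S(i)}$, $i\in I(x)$, which sends $x$ to $o$. With \eqref{e.fiber} it trivializes all the bundles $E\oplus N_{S'}$ near $x$, for $(x,S')\sim(x,S)$. The trivialization for $S'$ sends $\nu_i$ to $w_{S'(i)}$ for $i\notin I(x)$, and is the identity on $N_{S'}$. So these trivializations are compatible with \eqref{e.fiber} at all nearby points.

The vectors $x\in E_x$ form a section of $\cV$ with values in the quadric $H(W\oplus\RR o)$. In the trivialization above, this section is
\[t\longmapsto\Psi\big(w(u+t)-w(u)\big),\]
where $u$ is an interior point of the cone over the face $\{S(i):i\in I(x)\}$. By Corollary~\ref{c.right} and Remark~\ref{r.psi}, it is spacelike outside the cone points.

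The group $\Gamma$ acts on $\cV$ through its actions on $\wt T$ and $W$, and preserves the section. At a cone point the trivialization is canonical, $\Gamma$ acts in it by $\rho\oplus1$, and the section is $\Psi\circ w$. So we may extend the bundle trivially over each copy of $\wt K_R$, and the section by $\Psi\circ(\kappa F')$. This is spacelike for small $\kappa$, because $\wt K_R/\Gamma$ is compact.

Passing to the quotient, we get a flat bundle over $M$ with a spacelike section. Let
\[\sigma:\Delta\to\OO(W\oplus\RR o)\]
be its holonomy. Then $\sigma|_\Gamma=\rho\oplus1$. By Lemma~\ref{l.entire}, $M$ is aspherical, $\sigma$ is faithful, and $\sigma(\Delta)$ acts properly and cocompactly on a graph as in Theorem~\ref{t.BK}.

\subsection{The fundamental group is hyperbolic}

\begin{prop}\label{p.hyp}
The group $\Delta$ is hyperbolic. Consequently $\sigma$ is quasi-Fuchsian.
\end{prop}

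\begin{proof}
In $\wt M$, replace every lift of $\wt K_R$ by the cone which was removed. Since both are simply connected, we get a simply connected space $Y$, locally isometric to $\wh Y$. A fine geodesic triangulation of $P$ makes it a piecewise hyperbolic simplicial complex with finitely many shapes. The link of each point is the join of a round sphere with the link of a simplex of $\wt T$, possibly the empty simplex. All edges of the latter link have length $\pi/2$, and it is a flag complex. By Gromov's criterion, $Y$ is $\mathrm{CAT}(-1)$ \cite[II.5.4, II.5.18]{BH}. Its $1$-skeleton is therefore a hyperbolic graph \cite[I.7.45]{BH}.

The group $\Delta$ acts on this graph with finitely many orbits of edges and trivial edge stabilizers. The nontrivial vertex stabilizers are isomorphic to $\Gamma$. We check that each edge lies in finitely many circuits of a given length $l$. Let $a,a'$ be consecutive edges of such a circuit, meeting at a vertex $p$. The rest of the circuit stays at a definite distance from $p$. By comparison, its radial projection joins the directions of $a$ and $a'$ by a path of length $O(l)$ in the link of $p$. This link is locally finite with finitely many shapes. So $a$ leaves finitely many choices for $a'$, and the claim follows by going around the circuit.

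Thus $\Delta$ is hyperbolic relative to the infinite vertex stabilizers \cite[Definition 2]{Bo}. These are hyperbolic, so $\Delta$ is hyperbolic \cite[Corollary 2.41]{Os}. Theorem~\ref{t.BK} now applies.
\end{proof}

\subsection{Density and deformations}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Item (1) has been proved. To obtain (2) we first introduce a parameter. Halve $\varepsilon$ in \eqref{e.sos}, and put the remaining terms $\varepsilon t_i^2$ in $\|y\|^2$. Choose two nonadjacent vertices $i_0,i_1$ of $T$. The terms of the other vertices need only $n$ new coordinates, one for each color. For $i_0$ and $i_1$ use the two coordinates
\[\sqrt\varepsilon\,(t_{i_0}+t_{i_1}\sin\tau),\qquad\sqrt\varepsilon\,t_{i_1}\cos\tau,\qquad|\tau|<\pi/2.\]
Since $t_{i_0}t_{i_1}=0$, equation \eqref{e.sos} holds for every $\tau$. We get vectors $w_i^\tau$ and a continuous family $\sigma_\tau$ of quasi-Fuchsian representations of the same group $\Delta$, with $\dim U=k_0(n)+n+2$.

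For every top simplex $S$ of $\wt T$, the loops in $P\times\{S\}$ based at the chosen vertex of $P$ give a subgroup $\Pi_S$ of $\Delta$. It acts trivially on $N_S$, and by the holonomy of $P$ on the span of $o$ and the $w^\tau_{S(i)}$. The latter action is absolutely irreducible. So an isometry conjugating $\sigma_\tau$ to $\sigma_{\tau'}$ sends $o$ to $\pm o$, and each $w^\tau_i$ to $\pm w_i^{\tau'}$ with the same sign. For lifts of $i_0,i_1$, the product $\sca{w^\tau_{i_0}}{w^\tau_{i_1}}$ is a constant minus $\sin\tau$. Hence the $\sigma_\tau$ are pairwise nonconjugate.

Let $Z_\tau\subset W$ be the orthogonal of all the $w_i^\tau$. It is negative definite, being contained in $N_S$. If $(z,u)\in Z_\tau$, then $\sca z{\wh v}=-\sca uy$ is a $\Gamma$-invariant function on $c\wt L$. As $\wh v$ spans $V$, the vector $z$ is fixed by $\Gamma$ and is determined by $u$. So $\dim Z_\tau\leq\dim U$. Moreover the vectors of $Z_\tau$ give invariant parallel sections of $\cV$. Thus $\sigma_\tau$ is the sum of the trivial representation on $Z_\tau$ and of a quasi-Fuchsian representation $\sigma'_\tau$ on $Z_\tau^\perp$, which is the span of $o$ and the $w^\tau_i$.

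By Lemma~\ref{l.P}, the Lie algebra of the Zariski closure of $\sigma'_\tau(\Delta)$ contains every $o\wedge w^\tau_i$. Taking brackets, it contains every $w^\tau_i\wedge w^\tau_j$. So $\sigma'_\tau$ is Zariski dense. Choose $\tau$ in an open interval on which $\dim Z_\tau$ is constant. Then $\sigma'_\tau$ is not locally rigid.

Finally, some isometry of $W$ commuting with $\Gamma$ sends $Z_\tau$ into $U$. Indeed, if $z,u$ are fixed vectors with $Q(z)=Q(u)=-1$, one of $z\pm u$ is not isotropic, and the reflection along it commutes with $\Gamma$ and sends $z$ to $\mp u$. Apply this successively to the vectors of orthonormal bases. Therefore $\sigma'_\tau|_\Gamma$ is isometric to $\rho\oplus1_k$, with $1\leq k\leq k_0(n)+n+3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.main}]
For each of the finitely many classes of proper parabolic subgroups of $G$, there is a linear representation of $G$ which turns the corresponding Anosov representations into projective Anosov ones \cite[\S4]{GW}. By Remark~\ref{r.end} we may assume that it turns them into acausal Anosov ones. Add trivial factors, at least one of them positive, so that all these representations of $G$ have the same signature $(q_0,n)$. Apply Theorem~\ref{t.main}, and add trivial negative factors to reach $q=q_0+k(n)$.
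\end{proof}

\section{The group does not determine the smooth structure}

For a flat orthogonal bundle $\cV$ we denote by $\cV_+$ a maximal positive subbundle, which is unique up to isomorphism. We use the same letter for a representation and for its flat bundle over a classifying space. The tangent spaces of a spacelike submanifold of dimension $n$ are maximal positive subspaces. Hence $TK\simeq V_+$ for a conical filling, and $TM(\sigma)\simeq\cV_+$ for the flat bundle of $\sigma$.

\subsection{The tangent bundle}

\begin{lemma}\label{l.tang}
If $P$ is replaced by a suitable finite cover, then the Pontryagin classes of $M(\sigma)$ are $\varrho^*p_j(V_+)$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_n$ be the basis of a trivial positive bundle $\RR^n$. Extend $\nu_i$ as a parallel section of $E$ over a thin collar of $P_i$. Let $R_i$ be the rotation of $E\oplus\RR^n$ in the plane $(\nu_i,e_i)$ by an angle which goes from $\pi/2$ on $P_i$ to $0$ outside the collar. These rotations commute. Over $P\times\{S\}$, compose their product with the map $e_i\mapsto w_{S(i)}$. This gives an isometry
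\[E\oplus N_S\oplus\RR^n\to E\oplus W.\]
For $i\notin I(x)$ it sends $\nu_i$ to $w_{S(i)}$ and $e_i$ to $-\nu_i$. On $E_x'$ and the remaining $e_i$, it involves only the $w_{S(i)}$ with $i\in I(x)$. So it is compatible with \eqref{e.fiber}, and it is $\Gamma$-equivariant.

The bundle $\cV$ on $\wh M$ is pulled back from $\wh Y$ by the map which collapses the fillings. Hence on $M$ we have $\cV_+\oplus\RR^n\simeq\varrho^*V_+\oplus\mathrm{pr}^*E_+$, where $\mathrm{pr}:M\to P$ is the projection. Now $E_+\oplus\RR\simeq E$ is flat. By the theorem of Deligne and Sullivan \cite{DS}, its complexification is trivial on a finite cover of $P$.
\end{proof}

\subsection{Two representations with the same piecewise linear filling}
We use the $7$-torsion phenomenon by which Milnor showed that the tangent bundle is not a topological invariant \cite{Mi}. Let $B$ be the $10$-skeleton of the infinite lens space $B\ZZ/7$. Let $\chi$ be the standard character of $\ZZ/7$, put $x=c_1(\chi)$, and let $\theta$ be the real $8$-dimensional representation $\chi\oplus\chi\oplus\chi\oplus\chi^2$. Its total Pontryagin class is $(1+x^2)^3(1+4x^2)$, so
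\[p_1(\theta)=0,\qquad p_2(\theta)=x^4.\]

\begin{lemma}\label{l.PL}
Over $B$, the bundle $\theta$ is stably trivial as a PL bundle.
\end{lemma}

\begin{proof}
The reduced homology of $B$ is $7$-torsion, so obstructions with values in $2$-groups vanish. The obstruction in $H^4(B;\pi_4BO)$ is half of $p_1$, hence zero. So $\theta$ is stably trivial on the $7$-skeleton, and the next PL obstruction is the image of a class in $H^8(B;\pi_8BO)$. We have $\pi_8BPL\simeq\ZZ\oplus\ZZ/4$, and the cokernel of $\pi_8BO\to\pi_8BPL$ is the group $\ZZ/28$ of homotopy $7$-spheres \cite{Wi}. This map therefore vanishes after tensoring with $\ZZ/7$, and so does the obstruction. The groups $\pi_9BPL$ and $\pi_{10}BPL$ are $2$-groups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.exotic}]
Apply strict hyperbolization \cite{CD} to the $9$-dimensional lens space in $B$. It gives a closed aspherical $9$-manifold $X$ with hyperbolic fundamental group $\Gamma$, and a map to the lens space which is injective in cohomology modulo $7$. We pull back $\theta$ and $x$ by this map, so that $x^4\neq0$ in $H^8(X;\ZZ/7)$. The group $\Gamma$ is virtually compact special \cite{LR}, hence Anosov \cite{DFWZ}. By Remark~\ref{r.end} it has an acausal Anosov representation $V_0$. For $m\geq3$ put
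\[V^1=V_0^{\otimes7}\oplus\RR^8\oplus\RR^m,\qquad V^2=V_0^{\otimes7}\oplus\theta\oplus\RR^m,\]
the last two summands being positive definite. These representations are acausal Anosov, with the same signature. Their number $n$ of positive squares can be any large integer.

In $K$-theory, $(V_0^{\otimes7})_+$ is congruent to $(V_0)_+^{\otimes7}$ modulo $7$. The Chern character modulo $7$ is defined and multiplicative in degrees at most $8$, and in these degrees a seventh power is a constant. So $p_1$ and $p_2$ of $(V_0^{\otimes7})_+$ vanish modulo $7$. Consequently
\begin{equation}\label{e.p2}
p_2(V^1_+)=0,\qquad p_2(V^2_+)=x^4\neq0\qquad\text{in }H^8(\Gamma;\ZZ/7).
\end{equation}

Let $K^1,K^2$ be the fillings given by Proposition~\ref{p.fill}. Each $\partial\wt K^a$ is the complement in $\SS^{n-1}$ of a closed subset of a great sphere of codimension at least $3$. It is thus simply connected, and $\pi_1\partial K^a=\pi_1K^a$. The Whitehead group of $\Gamma$ vanishes \cite{BLR}, so $K^a$ is a thickening of $X$ in the sense of Wall. For $n\geq2\dim X+1$, PL thickenings of $X$ are classified by their stable PL tangent bundles \cite[\S5]{Wa}. By Lemma~\ref{l.PL} there is therefore a PL homeomorphism $K^1\to K^2$ inducing the identity of $\Gamma$. We use it to identify the cones over the two boundaries.

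Proposition~\ref{p.sos} gives triangulations $T^a$ and maps $\wh v^a$. Let $\Sigma_a$ be the sum of the squares of the coordinates of $T^a$. Apply Lemma~\ref{l.sub} to $T^2$ and the coordinates of $T^1$, and then Lemma~\ref{l.fold}. This shows that for some $\varepsilon'>0$ both functions $Q(\wh v^a)-\varepsilon'\Sigma_1$ are sums of squares of PL functions. Now apply Lemma~\ref{l.sub} to $T^1$, with all these functions and the coordinates of $T^2$. We obtain one triangulation $T$ for which \eqref{e.sos} holds for both $\wh v^1$ and $\wh v^2$, with maps $y^1,y^2$ into one Euclidean space.

The manifold of \S\ref{ss.M} depends only on $K$, $T$ and $P$. So Corollary~\ref{c.right}, \S\ref{ss.V} and Proposition~\ref{p.hyp} yield two quasi-Fuchsian representations $\sigma_1,\sigma_2$ of one group $\Delta$ into one group $\OO(q,n)$. The closed aspherical manifolds $M(\sigma_1)$ and $M(\sigma_2)$ are homeomorphic, by the Borel conjecture for hyperbolic groups in dimension at least $5$ \cite{BL}. Choose $P$ as in Lemma~\ref{l.tang}. Since $\varrho$ is a retraction, $\varrho^*$ is injective. By \eqref{e.p2}, the class $p_2$ vanishes modulo $7$ for $M(\sigma_1)$ and not for $M(\sigma_2)$. These manifolds are therefore not diffeomorphic.
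\end{proof}

\end{document}
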